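\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\co}{\colon\thinspace}
\newcommand{\Hy}{\mathcal H}
\newcommand{\Nb}{\mathcal N}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\sys}{\operatorname{sys}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{A J\o rgensen--Thurston theorem for maps between 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{57M50, 57K32, 53C24}
\keywords{Gromov simplicial volume, nonzero degree maps, Haken manifold, graph manifold, Dehn filling, natural map}

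\begin{abstract}
By theorems of Gromov, Thurston, Soma and Derbez, a degree one map $f\co M\to N$ between 3-manifolds of equal simplicial volume can only alter graph submanifolds. We describe what happens when the volumes are different.

For closed irreducible $M$ and $N$, we prove that $f$ is homotopic to a map which is a homeomorphism outside graph submanifolds and at most $C(\|M\|-\|N\|)$ tetrahedra. The constant $C$ is universal, and the linear rate is optimal. The case $N=S^3$ is the J\o rgensen--Thurston theorem. It follows that, for degree one maps of hyperbolic manifolds with bounded loss of volume, the domain comes from the target by one of finitely many local moves, up to Dehn filling, however large the manifolds are. We also prove a geometric version for maps of any nonzero degree.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Simplicial volume of a 3-manifold}
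The letters $M$ and $N$ always denote closed, connected, oriented, irreducible 3-manifolds. Let $\Hy(N)\subset N$ be the union of the interiors of the hyperbolic pieces in the geometric decomposition of $N$. We give it its complete hyperbolic metric. The Gromov simplicial volume satisfies
\[
v_3\|N\|=\vol\Hy(N),
\]
where $v_3=1.01\ldots$ is the volume of the regular ideal tetrahedron \cite{G,Th,S1}.

A \emph{graph manifold} is a compact orientable 3-manifold which can be cut along tori into Seifert fibered spaces. It may be empty or disconnected, and solid tori are allowed.

\subsection{Volume and nonzero degree maps}
The \emph{defect} of a map $f\co M\to N$ of degree $d\geq 1$ is the nonnegative number
\[
\delta(f)=\|M\|-d\,\|N\|.
\]
Its topological meaning is classical in two extreme cases.

The first is $\delta(f)=0$. If $M$ and $N$ are hyperbolic, then $f$ is homotopic to a covering, by Gromov and Thurston \cite{Th}. For Haken manifolds, Soma \cite{S2} obtained this conclusion on the hyperbolic pieces. Derbez \cite{D} found the additional numerical condition which extends it over the Seifert pieces.

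The second is $N=S^3$, where $\delta(f)=\|M\|$. By J\o rgensen and Thurston \cite{Th,KR}, the complement of a suitable graph submanifold of $M$ has a triangulation with at most $C\|M\|$ tetrahedra.

Our main result covers the whole range between these cases.

\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. For every degree one map $f\co M\to N$ there are decompositions
\[
M=M_0\cup M_1\cup M_2,\qquad N=N_0\cup N_1\cup N_2
\]
into compact, possibly empty, 3-dimensional submanifolds with disjoint interiors, such that:

(i) $f$ is homotopic to a map which restricts to a homeomorphism $h\co M_0\to N_0$, and $h(M_0\cap M_i)=N_0\cap N_i$ for $i=1,2$;

(ii) $M_1$ and $N_1$ are triangulated with at most $C\delta(f)$ tetrahedra each, and $h$ restricts to an isomorphism of subcomplexes $M_0\cap M_1\to N_0\cap N_1$;

(iii) $M_2$ and $N_2$ are graph manifolds.
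\end{theorem}

No bound is imposed on the volume, the diameter, the injectivity radius or the number of geometric pieces. The graph manifolds in (iii) cannot be omitted, since one can often pinch a graph submanifold without changing the simplicial volume.

\subsection{Volume and local moves}
For hyperbolic manifolds the graph pieces reduce to Dehn fillings.

\begin{definition}
A \emph{move of size at most $t$} consists of two compact 3-manifolds $P$ and $Q$, each triangulated with at most $t$ tetrahedra, and a simplicial isomorphism $\partial_0P\to\partial_0Q$ between unions of boundary components. All the other boundary components must be tori. We say that $M$ is \emph{obtained from $N$ by this move} if there are Dehn fillings $\hat P$ and $\hat Q$ along these tori, and an embedding $\hat Q\subset N$, such that
\[
M\cong(N\setminus\operatorname{int}\hat Q)\cup_{\partial_0}\hat P .
\]
\end{definition}

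For each $t$ there are only finitely many moves of size at most $t$.

\begin{theorem}\label{moves}
There is a universal constant $C$ such that, if $f\co M\to N$ is a degree one map between closed hyperbolic 3-manifolds, then $M$ is obtained from $N$ by a move of size at most $C\delta(f)$. Moreover $f$ is homotopic to a map which is the identity on the common part $N\setminus\operatorname{int}\hat Q$.
\end{theorem}

Let $\sys(N)$ denote the length of a shortest closed geodesic.

\begin{corollary}\label{count}
There is a universal constant $C$ such that the following hold for every closed hyperbolic 3-manifold $N$.

(i) Let $D\geq1$. The closed hyperbolic 3-manifolds which admit a degree one map to $N$ of defect at most $D$ are Dehn fillings of at most $(C(D+\|N\|))^{CD}$ compact manifolds.

(ii) A degree one map $f$ from a closed hyperbolic 3-manifold to $N$ is homotopic to an isometry as soon as $C\delta(f)<\max(1,\sys(N))$.
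\end{corollary}

For fixed $D$, the bound in (i) is polynomial in the volume of $N$. The J\o rgensen--Thurston theorem applied to the domain gives a superexponential bound.

\begin{remark}
The linear rate is optimal. Given a closed hyperbolic $N$, choose a closed hyperbolic $M$ with a degree one map to $N\#(S^1\times S^2)$, see \cite{BW}. Let $f\co M\to N$ be its composition with the pinch. A $k$-fold cover $N_k$ of $N$ gives a degree one map $M_k\to N_k$ of defect $k\delta(f)$, with $b_1(M_k)\geq b_1(N_k)+k$. By Mayer--Vietoris, a move of size at most $t$ changes $b_1$ by $O(t)$.
\end{remark}

\subsection{Maps of arbitrary degree}
The results above rest on a geometric statement valid in every nonzero degree. If $V$ is an open subset of a Riemannian manifold, let $V_R$ be the set of points at distance more than $R$ from the complement of $V$.

\begin{theorem}\label{geom}
For all $\epsilon\in(0,1]$ and $R\geq1$ there is a constant $C(\epsilon,R)$ with the following property. Let $f\co M\to N$ have degree $d\geq1$ and let $D>\delta(f)$. Then there are open sets $U\subset\Hy(M)$ and $V\subset\Hy(N)$, possibly empty, and a map $F$ homotopic to $f$, such that $F|U\co U\to V$ is a $d$-fold covering of class $C^1$ which is locally $(1+\epsilon)$-bilipschitz, and
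\[
\vol(\Hy(N)\setminus V_R)\leq C(\epsilon,R)\,D,\qquad
\vol(\Hy(M)\setminus U_R)\leq C(\epsilon,R)\,dD .
\]
\end{theorem}

\begin{corollary}\label{branched}
For every $\xi>0$ there is $\delta_0>0$ with the following property. Every map of positive degree and of defect less than $\delta_0$ between closed hyperbolic 3-manifolds is homotopic to a covering branched over a possibly empty link of closed geodesics, each shorter than $\xi$.
\end{corollary}

The number $\delta_0$ depends neither on the manifolds nor on the degree.

\subsection{Known results on stability}
Soma \cite{S3} proved that a degree one map between closed hyperbolic 3-manifolds is homotopic to an isometry when its defect is below a threshold which depends on an upper bound for the volume. He also gave an example showing that the analogous assertion fails in higher degree. Corollary \ref{branched} identifies the cause of this failure. Derbez \cite{D} proved a stability result for Haken manifolds, with a threshold depending on $M$. Bessi\`eres, Besson, Courtois and Gallot \cite{BBCG} proved a differentiable rigidity theorem under a lower Ricci bound, with a threshold depending on the diameter of the target; see also Connell \cite{Co}. All these results concern a small defect. Theorems \ref{main}, \ref{moves} and \ref{geom} allow any defect.

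Our tools are borrowed as follows. The map $F$ is a variant of the natural map of Besson, Courtois and Gallot \cite{BCG1,BCG2}. The Jacobian inequality is theirs, and so is the principle that near equality in it propagates to nearby points (see also \cite{BBCG}). The auxiliary metrics come from Leeb \cite{L}, and natural maps were applied to non-geometric 3-manifolds by Souto \cite{So}. The perturbation of Delaunay triangulations follows Breslin \cite{Br} and Boissonnat, Dyer and Ghosh \cite{BDG}.

The constants are not made explicit, and reducible manifolds and maps of degree zero are not treated.

\subsection{Organization of the paper}
Section 2 collects facts on metrics, volumes and thin parts.

In Section 3 we prove Theorem \ref{geom}. The natural map divides $M$ into a good part, where it is almost a local isometry, and a bad part. The defect bounds the volume of a whole neighborhood of the bad part. The degree then shows that the good part has the right number of sheets over most of $N$.

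In Section 4 we turn an almost isometry into a simplicial isomorphism. The thin parts need care, because their number and volume are not bounded by the defect. We match the thin parts of the two manifolds, and then triangulate their complements simultaneously.

Section 5 contains the remaining proofs.

\section{Preliminaries}

\subsection{Nonpositively curved metrics}

\begin{lemma}\label{metric}
Suppose that $\Hy(N)\neq\emptyset$. Let $K\subset\Hy(N)$ be compact and let $\sigma>0$. Then $N$ has a smooth metric which agrees with the hyperbolic metric on $K$, has sectional curvature in $[-1-\sigma,0]$, and has volume at most $\vol\Hy(N)+\sigma$.
\end{lemma}

\begin{proof}
We may assume that $N$ is not hyperbolic.

We first explain how to flatten a cusp $dr^2+e^{-2r}g_0$, of dimension two or three. Replace $e^{-r}$ by a function $k(r)$ for which $w=-k'/k$ decreases from $1$ to $0$ on a compact interval, with $|w'|\leq\sigma$. The curvatures $-w^2$ and $-w^2+w'$ lie in $[-1-\sigma,0]$. By translating the interval, we can end the cusp with a product collar whose cross-section is any sufficiently small multiple of $g_0$. The volume of the modified part tends to zero with this multiple.

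Let $G$ be the complement in $N$ of the truncated hyperbolic pieces. Each component of $G$ has boundary. By \cite[Theorem 3.2]{L}, $G$ has a nonpositively curved metric for which the boundary tori and the JSJ tori are flat and totally geodesic. The universal cover of each Seifert piece splits isometrically as the product of $\mathbb R$ and the universal cover of the base orbifold \cite[Section 2.3]{L}.

Let $t>0$ be small. Rescale the flat pieces by $t$. In each other Seifert piece, rescale the factor $\mathbb R$ by $t$. Give its base a cusped hyperbolic metric, flattened so that the boundary lengths are $t$ times the original ones. All the flat tori are rescaled by $t$, so the pieces still fit together. We obtain a metric on $G$ of curvature in $[-1-\sigma,0]$ and volume $O(t)$, which is a product near $\partial G$.

Now consider a cusp of $\Hy(N)$. Far beyond $K$, change its conformal type to that of the adjacent torus of $\partial G$, as in \cite[Proposition 2.3]{L}. This uses a metric $dr^2+e^{-2r}(\alpha_1(r)^2dx^2+\alpha_2(r)^2dy^2)$. Its curvature is within $\min(\sigma,1)$ of $-1$ if the $\alpha_i$ vary slowly enough. For small $t$, we can then flatten the cusp farther out so that it fits $\partial G$. Starting far enough out and taking $t$ small gives the volume bound.
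\end{proof}

\subsection{Two inequalities}
We write $\Nb_r(Z)$ for the open $r$-neighborhood of a set $Z$.

\begin{lemma}\label{nbhd}
For $0<r<R$ there is $c(r,R)$ such that $\vol\Nb_R(Z)\leq c(r,R)\vol\Nb_r(Z)$ for every subset $Z$ of a complete 3-manifold of curvature at least $-2$.
\end{lemma}

\begin{proof}
Take a maximal $2r$-separated subset of $Z$. The $r$-balls about its points are disjoint, and the $(R+2r)$-balls cover $\Nb_R(Z)$. Apply the Bishop--Gromov inequality at each center.
\end{proof}

The next lemma is the three-dimensional case of an inequality of \cite{BCG1}.

\begin{lemma}\label{matrix}
Let $A$ be a positive semidefinite symmetric $3\times3$ matrix of trace less than $1$, and put
\[
\varphi(A)=\frac{8}{3\sqrt3}\,\frac{\sqrt{\det A}}{\det(I-A)}.
\]
Then $\varphi(A)\leq1$, and $\varphi(A)\to1$ implies $A\to I/3$.
\end{lemma}

\begin{proof}
We may assume $\det A>0$. Rescaling $A$ to have trace one multiplies $\varphi$ by at least $(\operatorname{tr}A)^{-3/2}$, so it suffices to treat positive definite matrices of trace one. Let $e_2,e_3$ be the elementary symmetric functions of the eigenvalues $a_i$. Then $\det(I-A)=e_2-e_3$ and $e_2^2\geq3e_3$. Hence
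\[
\varphi(A)\leq\frac89\Big(1-\frac{e_3}{e_2}\Big)^{-1}.
\]
Finally $e_2/e_3=\sum1/a_i\geq9$, and this sum is close to $9$ only if each $a_i$ is close to $1/3$.
\end{proof}

\subsection{Thin parts}\label{thin}
In an orientable finite volume hyperbolic 3-manifold, let $\ell(x)$ be the length of a shortest essential loop based at $x$. Fix $\mu>0$ such that $e^{10}\mu<1$ is a Margulis number. A \emph{thin component} is a component of $\{\ell<\mu\}$. It is a cusp neighborhood or a tube about a closed geodesic.

The radius of such a tube tends to infinity as its core length tends to zero \cite{Me}. Fix $\mu_1<\mu/4$ such that a thin tube with core shorter than $2\mu_1$ has radius more than $10$. A thin component $T$ is \emph{long} if $\inf_T\ell<2\mu_1$. Let $u_T$ be the signed distance to $\partial T$, negative in $T$.

An isometry of complex length $l+i\vartheta$ moves a point at distance $t$ from its axis by the distance $q$ given by
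\[
\sinh^2(q/2)=\sinh^2(l/2)\cosh^2t+\sin^2(\vartheta/2)\sinh^2t .
\]
So in a Margulis tube, $\log\sinh(\ell/2)$ depends only on $t$ and increases at a rate between $\tanh t$ and $\coth t$. In a cusp the rate is $1$. This gives the following facts, with universal constants $c$ and $\Delta$.

\smallskip
(T1) The $5$-neighborhoods of the long components are disjoint embedded tubes and cusp neighborhoods. On $\{|u_T|\leq5\}$, the function $u_T$ is smooth with uniformly bounded second derivatives, and $\ell\geq e^{-10}\mu$.

(T2) Let $T$ be long, let $y$ lie in the component of $\{\ell<2\mu\}$ containing $T$, and let $0<\eta\leq1/2$. If $\ell(y)\leq(1+\eta)\mu$, then $u_T(y)\leq c\eta$. If $\ell(y)\geq\mu/(1+\eta)$, then $u_T(y)\geq-c\eta$.

(T3) Let $T$ be a thin component. If $\inf_T\ell<\mu_1/2$, then each point of $\overline T$ is joined in $\overline T$ to $\{\ell<\mu_1/2\}$ by a path of length at most $\Delta$. Otherwise any two points of $\overline T$ are joined in $\overline T$ by a path of length at most $\Delta$.

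\section{A good-bad decomposition with respect to nonzero degree maps}

In this section we prove Theorem \ref{geom}. If $\Hy(N)=\emptyset$, then $\vol\Hy(M)=v_3\delta(f)$ and we take $U=V=\emptyset$. Assume from now on that $\Hy(N)\neq\emptyset$. Then $\Hy(M)\neq\emptyset$ as well.

The construction depends on a small number $\sigma$, a large number $L$, and large compact sets $K_M\subset\Hy(M)$ and $K_N\subset\Hy(N)$. They will be fixed in \S\ref{choice}. Give $M$ and $N$ the metrics of Lemma \ref{metric}, and put
\[
s=2+2\sigma,\qquad\tau=\tanh^2L,\qquad\lambda=\Big(\frac{s}{2\tau}\Big)^3>1 .
\]
The \emph{depth} of a point of $M$ or $N$ is its distance to the complement of $K_M$ or $K_N$. The depth of a point of a universal cover is that of its projection.

\subsection{The natural map}
On each of the Hadamard manifolds $\tilde M$ and $\tilde N$, consider the smooth function
\[
\rho(p,q)=\log\cosh\operatorname{dist}(p,q).
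\]
In each variable, its gradient has norm less than $1$. By comparison, its Hessian is positive definite and has norm at most $2$.

We may assume that $f$ is smooth, so that its lift $\tilde f$ is Lipschitz. For $x\in\tilde M$, let $\nu_x$ be the probability measure on $\tilde M$ proportional to $e^{-s\rho(x,z)}dz$. The volume growth rate of $\tilde M$ is at most $2\sqrt{1+\sigma}<s$, so $\nu_x$ is well defined and has finite first moment. The function
\[
y\longmapsto\int\rho(y,\tilde f(z))\,d\nu_x(z)
\]
on $\tilde N$ is proper and has positive definite Hessian. Let $F(x)$ be its unique minimum point. By the implicit function theorem, $F$ is of class $C^1$. It is equivariant, so it descends to a map $F\co M\to N$. The geodesic homotopy joins $F$ to $f$.

At a point $x$, put
\[
a(z)=\nabla_y\rho(y,\tilde f(z))\big|_{y=F(x)},\qquad b(z)=\nabla_x\rho(x,z),
\]
and
\[
A=\int a\otimes a\,d\nu_x,\quad B=\int b\otimes b\,d\nu_x,\quad E=\int a\otimes b\,d\nu_x,\quad S=\int\Hess_y\rho\,d\nu_x .
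\]
Here $a\otimes b$ is the map $v\mapsto\langle b,v\rangle a$. The traces of $A$ and $B$ are less than $1$. Differentiating the identity $\int a\,e^{-s\rho(x,z)}dz=0$ gives
\begin{equation}\label{dF}
dF=s\,S^{-1}E .
\end{equation}

\begin{lemma}\label{jac}
If $F(x)$ has depth more than $L$, then
\begin{equation}\label{hess}
\tau(I-A)\leq S\leq\tau^{-1}(I-A),
\end{equation}
and $|\Jac F(x)|\leq\lambda$.
\end{lemma}

\begin{proof}
Let $y=F(x)$, $p=\tilde f(z)$ and $t=\operatorname{dist}(y,p)$. In the radial direction, $\Hess_y\rho$ has the eigenvalue $1-\tanh^2t=1-|a|^2$. On the orthogonal plane, it is $\tanh t$ times the shape operator $\Sigma$ of the sphere about $p$.

If $t\leq L$, then $\Sigma=(\coth t)I$. If $t>L$, then $\Sigma$ satisfies $\Sigma'+\Sigma^2=I$ on the last segment of length $L$ of $[p,y]$, with positive initial value. Its eigenvalues at $y$ therefore lie between $\tanh L$ and $\coth L$. In both cases $\Hess_y\rho$ lies between $\tau(I-a\otimes a)$ and $\tau^{-1}(I-a\otimes a)$. Integration gives \eqref{hess}.

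Suppose that $\det E\neq0$. By the Cauchy--Schwarz inequality, $E=A^{1/2}OB^{1/2}$ with $\|O\|\leq1$. Then \eqref{dF} and \eqref{hess} give
\begin{equation}\label{chain}
|\Jac F(x)|\leq\lambda\cdot|\det O|\cdot\varphi(A)\cdot\sqrt{27\det B}.
\end{equation}
Each of the last three factors is at most $1$.
\end{proof}

\subsection{Good points}
A point $x\in M$ is \emph{good} if it has positive depth, $F(x)$ has depth more than $L$, and $dF(x)$ preserves orientation and has its singular values strictly between $(1+\epsilon)^{-1}$ and $1+\epsilon$. The other points form a closed set $M_{\rm bad}$.

\begin{lemma}\label{spread}
There are $\beta,r_0\in(0,1/10)$, depending only on $\epsilon$, with the following property. Suppose that $\lambda\leq1+\beta$, that $x$ has depth more than $1$, that $F(x)$ has depth more than $L+1$, and that $\Jac F(x)\geq1-\beta$. Then all points within distance $r_0$ of $x$ are good.
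\end{lemma}

\begin{proof}
As $\beta\to0$ we have $s\to2$ and $\tau\to1$, and the last three factors of \eqref{chain} tend to $1$. By Lemma \ref{matrix} and the arithmetic-geometric mean inequality, $A$ and $B$ tend to $I/3$. Also $\det O>0$. So there is an orientation preserving linear isometry $O_0$ such that, at $x$,
\[
\|A-I/3\|\leq\omega(\beta),\qquad\|E-O_0/3\|\leq\omega(\beta),
\]
where $\omega$ is a universal function tending to $0$ with $\beta$.

Move away from $x$ along a unit speed geodesic, using parallel frames along it and along its image. As long as $A\leq I/2$ and the image has depth more than $L$, formulas \eqref{dF} and \eqref{hess} give $\|dF\|\leq2s/\tau\leq5$. The derivatives of $a(z)$ and $b(z)$ then have norms at most $10$ and $2$. The logarithmic derivative of the density of $\nu$ is at most $2s\leq5$ in absolute value. Hence the derivatives of $A$ and $E$ have norm at most $25$.

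For small $\beta$ and $r_0$, the two conditions therefore persist up to time $r_0$. During this time $A$ and $E$ stay within $\omega(\beta)+25r_0$ of $I/3$ and $O_0/3$. By \eqref{hess}, $S$ stays close to $2I/3$. By \eqref{dF}, $dF$ stays as close to $O_0$ as we wish.
\end{proof}

\subsection{Estimating the bad part}\label{choice}
Let $N'\subset N$ be the set of points of depth more than $L+1$. Choose $\sigma$ small and $L$ large, and then $K_M$ and $K_N$ large. Since $D>\delta(f)$ and $v_3<2$, we can arrange that $\lambda\leq1+\beta$, that
\begin{equation}\label{budget}
\lambda\vol M-d\vol N'\leq2D,
\end{equation}
and that each of the following sets has volume at most $D$:
\[
N\setminus N',\qquad\{x\in M:\operatorname{depth}(x)\leq1\},\qquad\Hy(M)\setminus K_M,\qquad\Hy(N)\setminus K_N .
\]
In the rest of this section, $O(D)$ denotes a quantity bounded by $D$ times a constant depending only on $\epsilon$ and $R$.

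Let $J$ be equal to $\Jac F$ on $F^{-1}(N')$ and to $0$ elsewhere. Then $J\leq\lambda$, and $\int_MJ=d\vol N'$ by the degree formula. So \eqref{budget} says that the nonnegative function $\lambda-J$ has integral at most $2D$. Hence $\{J<1-\beta\}$ has volume at most $2D/\beta$.

By Lemma \ref{spread}, each point of $\Nb_{r_0}(M_{\rm bad})$ either lies in this set or has depth at most $1$. Lemma \ref{nbhd} now gives
\begin{equation}\label{bad}
\vol\Nb_2(M_{\rm bad})=O(D).
\end{equation}

\subsection{Counting the sheets}
Put $W=M\setminus\Nb_1(M_{\rm bad})$ and $Z=F(\partial W)$, where $\partial W$ is the topological frontier.

A path of length less than $1/4$ starting on $Z$ lifts through $F$ to a path of length less than $1/2$ starting on $\partial W$. Thus $\Nb_{1/4}(Z)\subset F(\Nb_{1/2}(\partial W))$. The set $\Nb_{1/2}(\partial W)$ consists of good points and lies in $\Nb_2(M_{\rm bad})$. By \eqref{bad} and Lemma \ref{nbhd},
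\begin{equation}\label{Z}
\vol\Nb_{2R+1}(Z)=O(D).
\end{equation}

The map $F\co W\setminus F^{-1}(Z)\to N\setminus Z$ is a proper local homeomorphism. So the number $n(y)$ of preimages of $y$ in $W$ is locally constant on $N\setminus Z$. Define
\[
V=\{y\in N\setminus Z:n(y)=d\},\qquad U=W\cap F^{-1}(V).
\]
These sets are open, they lie in $K_N$ and $K_M$ respectively, and $\partial V\subset Z$. The map $F\co U\to V$ is a $d$-fold covering and is locally $(1+\epsilon)$-bilipschitz.

Let $y\in N'\setminus Z$ have no preimage in $M\setminus W$. All its preimages are then regular and positive, so $n(y)=d$. By Lemma \ref{jac} and the area formula, the points of $N'$ which have a preimage in $M\setminus W$ fill a volume at most $\lambda\vol(M\setminus W)=O(D)$. Therefore $\vol(N\setminus V)=O(D)$. Since $\partial V\subset Z$, estimate \eqref{Z} improves this to
\begin{equation}\label{V}
\vol(N\setminus V_{2R})=O(D).
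\end{equation}

Next let $U'=U\cap F^{-1}(V_{2R})$, and consider a path of length at most $R$ starting in $U'$. While it stays in $U$, its image stays in a compact subset of $V$, whose preimage in $U$ is compact. So the path cannot leave $U$, and $U'\subset U_R$. Lemma \ref{jac} gives $\lambda\vol U'\geq d\vol V_{2R}$. With \eqref{budget} and \eqref{V} we get
\[
\vol(M\setminus U_R)\leq\lambda\vol M-d\vol V_{2R}\leq2D+d\vol(N\setminus V_{2R})=d\cdot O(D).
\]

Finally, the sets $U_R$ and $V_R$ are the same for the auxiliary metrics as for the complete hyperbolic ones. Replacing $M$ and $N$ by $\Hy(M)$ and $\Hy(N)$ adds at most $D$ to each estimate. This proves Theorem \ref{geom}.\qed

\section{Almost isometries and triangulations}

Let $X$ and $Y$ be orientable finite volume hyperbolic 3-manifolds, possibly empty or disconnected. A \emph{core} of $X$ is a compact submanifold isotopic to the complement of a union of thin components which includes all the cusps.

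\begin{proposition}\label{triang}
There are universal constants $\eta$, $R$ and $C$ with the following property. Let $U\subset X$ and $V\subset Y$ be open, and let $F\co U\to V$ be a locally $(1+\eta)$-bilipschitz homeomorphism. Then there are triangulated cores $X^\circ=X_0\cup X_1$ and $Y^\circ=Y_0\cup Y_1$, each divided into two subcomplexes which are 3-manifolds with disjoint interiors, such that:

(i) there is a simplicial isomorphism $h\co X_0\to Y_0$ which takes $X_0\cap X_1$ onto $Y_0\cap Y_1$ and $X_0\cap\partial X^\circ$ onto $Y_0\cap\partial Y^\circ$;

(ii) $X_0\subset U$, and $h$ is homotopic in $Y$ to $F|X_0$;

(iii) $X_1$ has at most $C\vol(X\setminus U_R)$ tetrahedra, and $Y_1$ has at most $C\vol(Y\setminus V_R)$;

(iv) the triangulated core $Y^\circ$ depends only on $Y$, and has at most $C\vol Y$ tetrahedra.
\end{proposition}

The proof occupies the whole section. The number $\eta\leq1/10$ is chosen last, and no other constant depends on it. Note that $F(U_{2t})\subset V_t$ and $F^{-1}(V_{2t})\subset U_t$.

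\subsection{Matching the thin parts}
In a hyperbolic manifold, a null-homotopic loop of length $l$ can be contracted within distance $l$ of its base point. Hence $F$ and $F^{-1}$ take short essential loops, far from the frontier, to essential loops. For $x\in U_4$ this gives
\begin{equation}\label{ell}
(1+\eta)^{-1}\leq\ell(F(x))/\ell(x)\leq1+\eta\quad\text{if }\min(\ell(x),\ell(F(x)))<1 .
\end{equation}

A thin component of $Y$ is \emph{selected} if $\inf\ell<\mu_1$ on it. The same rule in $X$ could separate two corresponding tubes with core lengths close to $\mu_1$, so we use a different one. A thin component $T$ of $X$ is \emph{selected} if $\inf_T\ell<\mu_1/2$, or if $T$ contains a point $x\in U_4$ with $\ell(F(x))<\mu_1$. In both manifolds, all cusps are selected and all selected components are long.

Let $u_X$ be the signed distance to the boundary of the union of the selected components of $X$, negative inside them and truncated to $[-3,3]$. Define $u_Y$ in the same way.

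\begin{lemma}\label{match}
There are universal constants $R_0$ and $c_1$ such that $|u_X-u_Y\circ F|\leq c_1\eta$ on $U_{R_0}$.
\end{lemma}

\begin{proof}
All paths below have length at most $\Delta$, and start within distance $3$ of $U_{R_0}$ or of $F(U_{R_0})$. So \eqref{ell} applies along them if $R_0$ is large.

Let $x$ lie in the closure of a selected component $T$ of $X$. By (T3), a path in $\overline T$ joins $x$ to a point $x'$ with $\ell(F(x'))<\mu_1$. Thus $F(x')$ lies in a selected component $T'$ of $Y$. The image of the path lies in $\{\ell\leq(1+\eta)\mu\}$. By (T2) we get $u_Y(F(x))\leq c\eta$, and $|u_Y(F(x))|\leq c\eta$ if $x\in\partial T$.

Conversely, let $y$ lie in the closure of a selected component $T'$ of $Y$. A path in $\overline{T'}$ joins $y$ to a point $y'$ with $\ell(y')<\mu_1$. The point $F^{-1}(y')$ lies in a thin component of $X$, which is selected by definition. So $u_X(F^{-1}(y))\leq c\eta$, and $|u_X(F^{-1}(y))|\leq c\eta$ if $y\in\partial T'$.

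The statements about boundary points show that $|u_X|$ and $|u_Y\circ F|$ differ by $O(\eta)$ on $U_{R_0}$. The other statements show that, where $u_X$ and $u_Y\circ F$ have opposite signs, the positive one is at most $c\eta$. The lemma follows.
\end{proof}

\subsection{Matching the Delaunay triangulations}
Write $u$ for either $u_X$ or $u_Y$. On $\{u>-3\}$ we have $\ell\geq\mu_2=\min(\mu_1/2,e^{-10}\mu)$. Put $r=\mu_2/100$. The small configurations considered below may then be regarded as subsets of $\mathbb H^3$.

An ordered finite set is \emph{$(\theta,\Lambda)$-generic} if it is $r/4$-separated and satisfies the following condition. In each subset of three, four or five points, of diameter at most $\Lambda$, the last point has distance at least $\theta$ from the line, the plane or the sphere through the others. Spheres here include horospheres and equidistant surfaces. Up to isometry, such subsets form a compact family of configurations in general position.

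There is a universal $\theta_0>0$ with the following \emph{extension property} for $\theta\leq\theta_0$ and $\Lambda\leq12r$. Given a $(\theta,\Lambda)$-generic set and a ball of radius $r/4$ at distance at least $r/4$ from it, we can append a point of the ball and keep the set $(\theta,\Lambda)$-generic. Indeed, only a bounded number of lines, planes and spheres have to be avoided, and the $\theta$-neighborhood of each meets the ball in volume $O(\theta)$.

In $Y$, take a maximal $r$-separated subset of $\{u_Y\geq-2\}$. Move its points one after another, each by less than $r/4$, to obtain a $(\theta_0,12r)$-generic set $P_Y$. This set is $r/2$-separated, and each point of $\{u_Y\geq-2\}$ is within $5r/4$ of it.

In $X$, put $R_1=2R_0+2$ and start from $F^{-1}(P_Y\cap V_{R_1})$ with the induced order. A configuration in $\mathbb H^3$ is determined up to isometry by its mutual distances. So, by compactness, this set is $(\theta_0/2,10r)$-generic when $\eta$ is small. As long as some point of $\{u_X\geq-2\}$ has distance more than $2r$ from the current set, use the extension property to append a point within $r/4$ of it. The process ends with a finite set $P_X$.

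By Lemma \ref{match}, for small $\eta$, each point of $\{u_X\geq-2\}\cap F^{-1}(V_{R_1+1/2})$ was within $3r/2$ of the initial set. Hence no point has been added in $F^{-1}(V_{R_1+1})$.

In either manifold, a \emph{Delaunay tetrahedron} is the geodesic tetrahedron spanned by four points of the set which lie on a sphere of radius at most $2r$ with no point of the set inside. These tetrahedra triangulate a region containing $\{u\geq-3/2\}$. By genericity, they belong to a fixed compact family of nondegenerate tetrahedra.

Put $R_2=R_1+2$. A Delaunay tetrahedron which meets $V_{R_2}\cap\{u_Y\geq-3/2\}$, or the preimage of this set under $F$, has circumradius at most $3r/2$. By genericity and compactness, all the other points of the set lie at a definite distance outside its circumsphere. This persists when the mutual distances change by a factor close enough to $1$. So, for small $\eta$, the corresponding four points of the other manifold also span a Delaunay tetrahedron.

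Let $\Omega_Y$ be the union of the Delaunay tetrahedra meeting $V_{R_2}\cap\{u_Y\geq-1\}$. Let $\Omega_X$ be the union of the corresponding tetrahedra of $X$. We use on geodesic simplices the barycentric coordinates of the hyperboloid model. They define a simplicial isomorphism
\[
h\co\Omega_X\to\Omega_Y
\]
which agrees with $F$ on vertices. As $\eta\to0$, the map $F$ becomes uniformly close to an isometry on each ball of radius $10r$ centered in $\Omega_X$, by the Arzel\`a--Ascoli theorem. Hence
\begin{equation}\label{close}
\sup_{\Omega_X}\operatorname{dist}(h,F)\to0\quad\text{as }\eta\to0,
\end{equation}
uniformly in all the data.

\subsection{Cutting off the thin parts}
Apply to each Delaunay tetrahedron the $m$-th edgewise subdivision determined by the order of its vertices \cite{EG}. These subdivisions agree on common faces and are preserved by $h$. In barycentric coordinates, each small tetrahedron is a translate of $1/m$ times one of finitely many fixed tetrahedra.

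Consider a function $\bar u$ which is affine on the small tetrahedra, and whose value at each vertex is nonzero and within $1/m^2$ of that of $u$. By (T1) and compactness of the family of Delaunay tetrahedra, the derivative of $\bar u-u$ is $O(1/m)$ on each small tetrahedron meeting $\{|u|\leq1\}$. Fix a universal $m$ so large that, for every such $\bar u$, we have $|\bar u-u|\leq1/10$, and the derivative of $\bar u$ along $\nabla u$ is at least $1/2$ on $\{|u|\leq1\}$.

The surface $\{\bar u=0\}$ then meets each radial segment of the collar $\{|u|\leq1\}$ exactly once. Therefore $\{\bar u\geq0\}$ is a core.

Choose such a function $\bar u_Y$ on $Y$, with vertex values within $1/(2m^2)$ of those of $u_Y$. By Lemma \ref{match} and \eqref{close}, if $\eta$ is small we can choose $\bar u_X$ equal to $\bar u_Y\circ h$ on $\Omega_X$. We now fix $\eta$, requiring also that the distance in \eqref{close} be less than $r$. Put
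\[
X^\circ=\{\bar u_X\geq0\},\qquad Y^\circ=\{\bar u_Y\geq0\}.
\]
These cores meet the small tetrahedra in polytopes which are convex in barycentric coordinates. We triangulate them by barycentric subdivision. Then $h$ restricts to a simplicial isomorphism $\Omega_X\cap X^\circ\to\Omega_Y\cap Y^\circ$.

\subsection{Counting the tetrahedra}
Let $\Gamma_Y$ be the union of the closed tetrahedra of $Y^\circ$ which are not contained in $V_{R_2}$. The set $Y^\circ\setminus\Gamma_Y$ lies in the interior of $\Omega_Y$. Its preimage under $h$ is a union of open simplices, and it is open in $X^\circ$ by invariance of domain. So the complement $\Gamma_X$ of this preimage is a subcomplex of $X^\circ$.

Pass to second barycentric subdivisions. Let $X_1$ and $Y_1$ be the simplicial neighborhoods of $\Gamma_X$ and $\Gamma_Y$, and let $X_0$ and $Y_0$ be the closures of their complements. All four are 3-manifolds \cite[Chapter 3]{RS}. The complexes $X_0$ and $Y_0$ consist of the simplices disjoint from $\Gamma_X$ and $\Gamma_Y$. As $h$ is a homeomorphism $X^\circ\setminus\Gamma_X\to Y^\circ\setminus\Gamma_Y$ respecting simplices, we get (i). The homotopy along short geodesics gives (ii).

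By construction $\Gamma_Y$ misses $V_{R_2+1}$. A point $x$ of $X^\circ\cap U_{2R_2+4}$ satisfies $F(x)\in V_{R_2+2}$ and $u_Y(F(x))\geq-1/5$. Its Delaunay tetrahedron therefore belongs to $\Omega_X$, and $h(x)\notin\Gamma_Y$. So $\Gamma_X$ misses $U_{2R_2+4}$.

Put $R=2R_2+6$, and consider the vertices of the Delaunay tetrahedra which meet $X_1$ or $Y_1$. The balls of radius $r/8$ about them are embedded and disjoint, and they lie outside $U_R$ or $V_R$ respectively. Each vertex belongs to a bounded number of Delaunay tetrahedra, and each of these has been cut into a bounded number of pieces. This proves (iii).

The same count applies to the whole of $Y^\circ$, whose construction used only $Y$. This proves (iv) and completes the proof of Proposition \ref{triang}.\qed

\section{Proof of the Theorems and Corollaries}

\subsection{Proof of Theorem \ref{main}}
Let $\eta$ and $R$ be the constants of Proposition \ref{triang}, and let $D>\delta(f)$. Apply Theorem \ref{geom} with $\epsilon=\eta$. Since $d=1$, the map $F\co U\to V$ is a homeomorphism. Apply Proposition \ref{triang} with $X=\Hy(M)$ and $Y=\Hy(N)$. Put $M_i=X_i$ and $N_i=Y_i$ for $i=0,1$. Let $M_2$ and $N_2$ be the closures of $M\setminus X^\circ$ and $N\setminus Y^\circ$.

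Each of $M_2$ and $N_2$ consists of the complement of the truncated hyperbolic pieces, together with some solid tori. This proves (iii). Assertion (i) follows from the proposition and the homotopy extension property.

The manifolds $M_1$ and $N_1$ have at most $CD$ tetrahedra, with $C$ universal. Take $D$ so close to $\delta(f)$ that $CD$ and $C\delta(f)$ have the same integer part. This proves (ii).\qed

\subsection{Proof of Theorem \ref{moves}}
Use the decompositions just constructed, and assume that $f=h$ on $M_0$. Now $M_2$ and $N_2$ are unions of solid tori whose cores are closed geodesics.

First consider a component $T$ of $M_2$ disjoint from $M_1$. Then $h(\partial T)$ bounds a component $T'$ of $N_2$ disjoint from $N_1$, and each such $T'$ arises in this way. The image of the meridian of $T$ is null-homotopic in $N$. Since the core of $T'$ has infinite order, this image is the meridian of $T'$. So $h$ extends to a homeomorphism $T\to T'$. As $\pi_2(N)=\pi_3(N)=0$, the extension is homotopic to $f|T$ relative to $\partial T$. Add all these solid tori to the common part.

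Let $\hat P$ be the union of $M_1$ and the remaining components of $M_2$, and define $\hat Q\subset N$ likewise. Then $h$ identifies $M\setminus\operatorname{int}\hat P$ with $N\setminus\operatorname{int}\hat Q$. Remove a smaller concentric open solid torus from each remaining component. We obtain manifolds $P$ and $Q$, of which $\hat P$ and $\hat Q$ are Dehn fillings. The manifold $P$ is the union of $M_1$ and collars $\partial T\times[0,1]$.

Each of these tori $\partial T$ is the union of the nonempty triangulated surface $\partial T\cap M_1$ and the surface $\partial T\cap M_0$. The latter may contain very many triangles. However, each of its components has genus at most one and has nonempty boundary contained in $M_1$. So we can retriangulate it, relative to its boundary, with a number of triangles linear in the number of boundary edges. Carry the new triangulation to $N$ by $h$, and give the collars their product triangulations.

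Now $P$ and $Q$ have at most a universal constant times $\delta(f)$ tetrahedra, and $h\co\partial\hat P\to\partial\hat Q$ is simplicial. This is the required move.\qed

\subsection{Proof of Corollary \ref{count}}
Let $C_0$ be the constant of Theorem \ref{main}.

(i) The domain $M$ is a Dehn filling of $M_0\cup M_1$. By Proposition \ref{triang}(iv), $M_0$ is obtained by deleting at most $C_0D$ tetrahedra from a fixed triangulation with $O(\|N\|)$ tetrahedra. There are at most $(O(1+\|N\|))^{C_0D}$ ways to do this. We then add at most $C_0D$ tetrahedra. Their faces are glued to one another and to the faces exposed by the deletion, or are left free. There are $(O(D))^{O(D)}$ ways to do this. The bound follows.

(ii) If $C_0\delta(f)<1$, then $M_1$ and $N_1$ are empty. The preceding proof shows that $f$ is homotopic to a homeomorphism.

Now suppose that $\sys(N)\geq1$ and $2C_0\delta(f)<\sys(N)$. Then $N_2$ is empty, and $N_1$ is covered by the interiors of at most $C_0\delta(f)$ closed unit balls. Two balls which meet lie in a ball whose radius is the sum of theirs. After repeated merging, $N_1$ is covered by disjoint balls of radius less than $\sys(N)/2$. These balls are embedded.

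Let $N^*\subset N_0$ be the complement of their interiors. Each boundary sphere of $h^{-1}(N^*)$ bounds a ball in $M$. This ball cannot contain $h^{-1}(N^*)$, whose fundamental group maps onto $\pi_1N$. So $h$ extends over the balls to a homeomorphism $M\to N$. It induces the same homomorphism as $f$, and hence is homotopic to $f$.

In both cases Mostow rigidity gives an isometry.\qed

\subsection{Proof of Corollary \ref{branched}}
We may assume that $\xi<\mu$. Let $N^\circ=\{\ell\geq\xi\}$. It is the complement of disjoint open tubes about the closed geodesics shorter than $\xi$. Choose $\delta_0$ so that $C(1,1)\delta_0$ is less than the volume of a ball of radius $\xi/2$ in $\mathbb H^3$. Apply Theorem \ref{geom} with $\epsilon=R=1$ and $D=\delta_0$.

A point of $N^\circ\setminus V$ would be the center of an embedded ball of radius $\xi/2$ disjoint from $V_1$. Hence $N^\circ\subset V$, and $M^\circ=U\cap F^{-1}(N^\circ)$ is a $d$-fold cover of $N^\circ$.

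The group $\pi_1N^\circ$ maps onto $\pi_1N$. So the fundamental group of each component of $M^\circ$ has image of finite index in $\pi_1N$. The fundamental group of each boundary torus of $M^\circ$ has nontrivial image in $\pi_1N$, so this torus does not lie in a ball of $M$. Since $M$ is hyperbolic, the torus bounds a solid torus. This solid torus has cyclic fundamental group, so it contains no component of $M^\circ$. It follows that $M$ is obtained from $M^\circ$ by attaching solid tori.

The meridian of each of these maps to a curve on $\partial N^\circ$ which is null-homotopic in $N$, that is, to a multiple of a meridian. After an isotopy, the covering of boundary tori therefore has the form
\[
(z,w)\longmapsto(z^kw^j,w^l),\qquad kl\neq0,
\]
in coordinates on $\partial D^2\times S^1$. The same formula on $D^2\times S^1$ defines a covering branched at most along the core. We obtain a branched covering $M\to N$, which is homotopic to $F$ because $\pi_2(N)=\pi_3(N)=0$.\qed

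\end{document}
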